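\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mtheorem}{Theorem}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\norm}{\trianglelefteq}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\ov}{\overline}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\A}{\mathcal{A}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
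\newcommand{\Syl}{\operatorname{Syl}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1:}}

\title{Fusion systems without generalized pearls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Exotic fusion systems are abundant at odd primes. Most of the known ones have a
generalized pearl, a radical subgroup on which a group $SL_2(q)$ acts with a
natural module as its only noncentral chief factor. We prove that for
$p\geq 11$ every exotic fusion system has one. More precisely, if a saturated
fusion system at such a prime has no generalized pearl, then each of its
components is the fusion system of a simple group of Lie type in characteristic
$p$. Nothing is assumed about the underlying $p$-group, and the local
subsystems are not assumed to be known or constrained. The result is false for
$p=7$.
\end{abstract}

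\maketitle

\section{Introduction}

This paper belongs to the effort to classify the simple saturated fusion systems
and to explain where the exotic ones come from. A saturated fusion system $\F$
over a finite $p$-group $S$ is a category modeled on the conjugation maps that a
finite group induces between the subgroups of a Sylow $p$-subgroup. It is
\emph{realizable} if it actually comes from a finite group, and \emph{exotic}
otherwise. At the prime $2$, Solomon has conjectured that the Benson--Solomon
systems \cite{LO} are the only simple exotic examples. At odd primes there are
many families, and it is a standing problem to account for them; see
\cite[Section~III.7]{AKO} and \cite[Section~7]{AO}.

As for finite simple groups, the classification problem has two halves. One
concerns systems in which some local subsystem has a component. For $p=2$ this
is the subject of Aschbacher's program \cite{AschbacherFSCT}, within which Henke
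and Lynd \cite{HL} showed, under an inductive hypothesis, that a
Benson--Solomon component in an involution centralizer leads to no new simple
system.

In the other half, the generic examples come from the groups of Lie type in
characteristic $p$, and much less is known. Henke and Salati \cite{HS} have begun
to carry over the program of Meierfrankenfeld, Stellmacher and Stroth \cite{MSS}
to fusion systems having a large subgroup. Van Beek \cite{vB} has treated the
systems governed by two $\Aut_\F(S)$-invariant essential subgroups, and Onofrei
\cite{Onofrei} those in which a suitable family of parabolic subsystems is given
in advance. Obstructions to pushing up were studied by Aschbacher
\cite{AschbacherGen} and Henke \cite{Henke}. Here we identify the systems of Lie
type, in all ranks and for all $p\geq 11$, from the absence of a single local
configuration.

That configuration is a version of Grazian's pearls \cite{Grazian}. A
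\emph{pearl} is an essential subgroup which is elementary abelian of order $p^2$
or nonabelian of order $p^3$, and pearls are present in a large share of the
known exotic systems. For $p\geq5$, call a subgroup $K$ of a finite group an
\emph{$SL_2$-block} if $K$ is perfect and subnormal and
\[
K/Z(K)\cong \FF_q^2\rtimes SL_2(q)\quad\text{for some power $q$ of $p$.}
\]
A \emph{generalized pearl} of $\F$ is a fully normalized, centric and radical
subgroup $R$ such that the model of $N_\F(R)$ has an $SL_2$-block. In this case
$\Out_\F(R)$ has a component $SL_2(q)$ whose only noncentral chief factor on $R$
is a natural module. Every pearl is a generalized pearl.

\begin{mtheorem}\label{T:main}
Let $p\geq 11$ and let $\F$ be a saturated fusion system over a finite
$p$-group. Assume that $\F$ has no generalized pearl. Then each component of
$\F$ is the $p$-fusion system of a finite simple group of Lie type in
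characteristic $p$ and of Lie rank at least $2$.
\end{mtheorem}

By a theorem of Broto, M{\o}ller, Oliver and Ruiz \cite[Corollary~B]{BMOR}, a
saturated fusion system is realizable if all its components are. So
Theorem~\ref{T:main} has the following consequence.

\begin{mcorollary}\label{C:main}
For $p\geq 11$, every exotic fusion system over a finite $p$-group has a
generalized pearl. Every simple fusion system over a nonabelian $p$-group either
has a generalized pearl or is the fusion system of a simple group of Lie type in
characteristic $p$.
\end{mcorollary}

Inspection of the parabolic subgroups shows that $PSL_3(q)$ and $PSp_4(q)$ are
the only simple groups of Lie rank at least $2$ whose fusion systems in the
defining characteristic have generalized pearls. Thus all the other groups in
Theorem~\ref{T:main} do occur. The bound on $p$ is best possible, since an
exotic $7$-fusion system found by Parker and Semeraro has no generalized pearl
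(Remark~\ref{R:seven}). We do not classify the systems which have generalized
pearls, and our methods say nothing about Solomon's conjecture itself.

The main step in the proof is a theorem on amalgams. Call a finite group
\emph{Lie-free} if it has no composition factor of Lie type in characteristic
$p$. The other terms below are standard and are recalled in
Section~\ref{SS:minpar}.

\begin{mtheorem}\label{T:amalgam}
Let $p\geq 11$, and let $P_1$ and $P_2$ be finite groups of characteristic $p$
with a common Sylow $p$-subgroup $S$. Assume that $P_1$ is minimal parabolic,
that $P_2$ is $p$-irreducible and Lie-free, and that no nontrivial subgroup of
$S$ is normal in both groups. Then $O^p(P_1)$ has a quotient $SL_2(q)$ for some
power $q$ of $p$, and $[O_p(P_1),O^p(P_1)]\leq O_p(P_2)$.
\end{mtheorem}

We apply this to the intersection $A$ of the groups $O_p(P)$, as $P$ runs over
the $p$-irreducible Lie-free overgroups of $S$ in a linking locality for $\F$.
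It turns out that $A$ is centric and that, in each overgroup of $S$, it is a
Sylow subgroup of a normal subgroup built from groups of Lie type. In the
absence of generalized pearls, $A$ is strongly closed, and the rank one
subgroups above $A$ can be assembled into a finite group with a $BN$-pair.

Several of the techniques are classical. Theorem~\ref{T:amalgam} is proved by
the amalgam method of Goldschmidt \cite{Goldschmidt}, with arguments of Baumann
and Stellmacher of the kind presented in \cite[Chapters~9 and 10]{KS}. The
induction on normalizers follows Alperin and Gorenstein \cite{AG}. The use of a
torus to produce a $BN$-pair goes back to Niles \cite{Niles}, and the
construction of a group from rank two data to Tits \cite{TitsAmalgam}. Since no
ambient group is available to us, we prove the versions of these results that we
need. The classification of the finite simple groups enters our argument in
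Proposition~\ref{P:quartic}.

The paper is organized as follows. Section~\ref{S:prelim} states the results we
quote and ends with a table of definitions. In Section~\ref{S:quartic} we show
that Lie-free groups admit no quartic action. Section~\ref{S:groups} contains
lemmas on the overgroups of a Sylow subgroup in a finite group, and
Theorem~\ref{T:amalgam} is proved in Section~\ref{S:amalgam}. We construct the
subgroup $A$ in Section~\ref{S:closed} and attach a finite Coxeter group to it
in Section~\ref{S:coxeter}. The proof of Theorem~\ref{T:main} is completed in
Section~\ref{S:proof}.

\section{Preliminaries}\label{S:prelim}

\textbf{Throughout the paper, $p$ is a prime with $p\geq 11$.} Maps are written
on the right. We write $[V,Y;n]$ for $[V,Y,\dots,Y]$ with $n$ copies of $Y$. We
use \cite{KS} for finite groups and \cite{AKO} for fusion systems.

\subsection{Linking localities}\label{SS:loc}
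Let $\F$ be a saturated fusion system over $S$. By \cite{Chermak}, $\F$ has a
centric linking locality $\L$. This is a partial group containing $S$, and we
need only the following properties. Let $D\leq S$ be centric.
\begin{itemize}
\item $N_\L(D)$ is a finite group which contains $N_S(D)$, in which $D$ is
self-centralizing, and whose elements induce morphisms of $\F$. The subgroup $D$
is radical if and only if $D=O_p(N_\L(D))$.
\item $D$ is fully normalized if and only if $N_S(D)\in\Syl_p(N_\L(D))$. In this
case $N_\L(D)$ is the model of $N_\F(D)$.
\item Each morphism of $\F$ defined on $D$ is conjugation by some $f\in\L$.
Whenever $D^f\leq S$, conjugation by $f$ is an isomorphism from $N_\L(D)$ to
$N_\L(D^f)$.
\item If a subgroup of $N_\L(D)$ normalizes a centric subgroup $D'\leq N_S(D)$,
then it is also a subgroup of $N_\L(D')$.
\end{itemize}
A \emph{parabolic subgroup of $\L$} is a group $M$ with $S\leq M\leq N_\L(D)$
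for some centric $D\norm S$.

\subsection{Minimal parabolic groups}\label{SS:minpar}
Let $P$ be a finite group and $T\in\Syl_p(P)$. Then $P$ has \emph{characteristic
$p$} if $C_P(O_p(P))\leq O_p(P)$. Suppose that $T$ is not normal in $P$. Then
$P$ is \emph{minimal parabolic} if $T$ lies in a unique maximal subgroup of $P$.
It is \emph{$p$-irreducible} if each $N\norm P$ satisfies $O^p(P)\leq N$ or
$T\cap N\leq O_p(P)$.

By the Frattini argument, minimal parabolic groups are $p$-irreducible. By
induction, each finite group $Y$ with Sylow subgroup $T$ is generated by
$N_Y(T)$ and the minimal parabolic subgroups containing $T$. We often use that,
in a $p$-irreducible group $P$, the normal closure of a $p$-subgroup not
contained in $O_p(P)$ contains $O^p(P)$.

The next two theorems are special cases, for our primes, of results of Bundy,
Hebbinghaus and Stellmacher. The first is the Local $C(G,T)$ Theorem.

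\begin{theorem}[\cite{BHS}]\label{T:CGT}
Let $G$ be a finite group of characteristic $p$ and $1\neq T\in\Syl_p(G)$. If
$G$ is not generated by the normalizers of the nontrivial characteristic
subgroups of $T$, then $G$ has an $SL_2$-block.
\end{theorem}

\begin{theorem}[{\cite[Section~5]{BHS}, \cite[Appendix~C]{MSS}}]\label{T:FF}
Let $G$ be minimal parabolic with $O_p(G)=1$, and let $V$ be a finite faithful
$\FF_pG$-module. Suppose that $Y\neq1$ is an elementary abelian $p$-subgroup of
$G$ with $|V:C_V(Y)|\leq |Y|$. Then equality holds, and
$O^p(G)=K_1\times\dots\times K_m$, where the $K_i\cong SL_2(q)$ are permuted
transitively by a Sylow $p$-subgroup. Moreover, $[V,O^p(G)]$ is the direct sum
of the natural modules $[V,K_i]$, and $Y$ is a product of Sylow $p$-subgroups of
some of the $K_i$.
\end{theorem}

We also need the classification of weak $BN$-pairs of rank $2$ by Delgado and
Stellmacher.

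\begin{theorem}[{\cite[Theorem~A]{DS}}]\label{T:DS}
Let $P_1\geq B\leq P_2$ be an amalgam of finite groups in which no nontrivial
subgroup of $B$ is normal in both $P_1$ and $P_2$. Suppose that each $P_i$ has
characteristic $p$ and has a normal subgroup $X_i\geq O_p(P_i)$ such that
$P_i=X_iB$, $B\cap X_i$ is a Sylow $p$-normalizer in $X_i$, and $X_i/O_p(P_i)$
is $(P)SL_2(q_i)$ or $(P)SU_3(q_i)$ for a power $q_i$ of $p$. Then the amalgam
is isomorphic to that of a Borel subgroup and its two maximal parabolic
overgroups in a group $G$ with $K\leq G\leq\Aut(K)$, where $K$ is simple of Lie
type in characteristic $p$ and of Lie rank $2$.
\end{theorem}

\subsection{Groups of Lie type}\label{SS:Lie}
A \emph{Lie product} is a central product, possibly trivial, of quasisimple
groups of Lie type in characteristic $p$. Let $E$ be a Lie product, let
$U\in\Syl_p(E)$, and let $I$ be the set of nodes of the diagram of its building.
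For $J\subseteq I$, let $X_J$ be the subgroup generated by the $p$-elements of
the parabolic subgroup of type $J$ containing $U$, so that $X_\varnothing=U$.
Put $X_i=X_{\{i\}}$, $Q_i=O_p(X_i)$ and $L_i=O^p(X_i)$. As $p\geq11$, the
following standard facts hold without exceptions; see
\cite[Chapters~2, 3 and 6]{GLS3}.

\begin{itemize}
\item[(L1)] The center and the Schur multiplier of $E$ are $p'$-groups. Each
$X_J/O_p(X_J)$ is a Lie product, and $O_p(X_J)\neq1$ if $J\neq I$. The $Q_i$ are
distinct, and $X_i/Q_i$ is $(P)SL_2(q_i)$ or $(P)SU_3(q_i)$. The groups $E$,
$N_E(U)$ and $U$ are generated by the $X_i$, the $N_{X_i}(U)$ and the
$U\cap L_i$, respectively. The system $\F_U(E)$ is generated by the $\F_U(X_i)$.
\item[(L2)] (Tits' lemma.) If $U\leq X\leq E$, then $O^{p'}(X)=X_J$ for some $J$.
\item[(L3)] The group $N_E(U)/U$ is abelian, and $U/\Phi(U)$ is the direct
product of the groups $U/Q_j\Phi(U)$. Fix a generator $\lambda$ of
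$\FF_p^\times$, and let $t_i\in N_{X_i}(U)/U$ correspond to
$\mathrm{diag}(\lambda,\lambda^{-1})$ or $\mathrm{diag}(\lambda,1,\lambda^{-1})$.
Then $t_i$ acts on $U/Q_j\Phi(U)$ as a scalar $\lambda^{a(i,j)}$, with signs
chosen so that $a(i,i)$ is $2$ in type $SL_2$ and $1$ in type $SU_3$. For
$i\neq j$, we have $a(i,j)\in\{-1,-2,-3\}$ if $i$ and $j$ are adjacent, and
$a(i,j)=0$ otherwise. In particular, $U\cap L_i\nleq Q_j$ if $i$ and $j$ are
adjacent.
\item[(L4)] An automorphism of $E$ normalizing $U$ permutes the $t_i$ as it
permutes the nodes. If two adjacent nodes lie in one of its orbits, they span a
diagram of type $A_2$. If it has $p$-power order and centralizes $N_E(U)/U$,
then it is induced by an element of $U$.
\item[(L5)] Let $H_0$ be a complement to $U$ in $N_E(U)$. Then $C_U(H_0)=1$, and
the chambers fixed by $H_0$ form an apartment. Any elements
$n_i\in N_{X_i}(H_0)-H_0$ induce its fundamental reflections and satisfy the
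braid relations.
\end{itemize}
For the last assertion, note that $n_i$ lies in the group $K_i$ generated by the
$i$th fundamental root group and its opposite. The quotient of the two sides of
a braid relation lies in $K_i\cap K_j$, which is trivial in the universal cover.

\begin{definition}\label{D:good}
Let $Y$ be a finite group. Write $Y^\circ$ for the preimage in $Y$ of the product
of those components of $Y/O_p(Y)$ which are of Lie type in characteristic $p$.
A $p$-subgroup $A$ is \emph{good} in $Y$ if it is a Sylow subgroup of
$G=\gen{A^Y}$ and $G/O_p(G)$ is a Lie product. In this case, the preimages in
$G$ of the subgroups $X_i$ of $G/O_p(G)$ containing $A/O_p(G)$ are the
\emph{rank one subgroups of $Y$ over $A$}.
\end{definition}

By (L2), the rank one subgroups over $A$ are exactly the subgroups $X\leq Y$ for
which $A\in\Syl_p(X)$ and $X/O_p(X)$ is a Lie product with one node. If
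$T\in\Syl_p(Y)$, then $T\cap Y^\circ$ is good in $Y$.

\subsection{Summary of definitions}
The following table lists the less standard terms.

\medskip
\begin{center}
\begin{tabular}{|l|p{2.7in}|l|}
\hline
\textbf{Term} & \textbf{Description} & \textbf{Reference}\\
\hline
$SL_2$-block & perfect subnormal $K$ with $K/Z(K)\cong\FF_q^2\rtimes SL_2(q)$ & Section~1\\
\hline
Lie-free & no composition factor of Lie type in characteristic $p$ & Section~1\\
\hline
Lie product & central product of quasisimple groups of Lie type in characteristic $p$ & Section~\ref{SS:Lie}\\
\hline
$Y^\circ$ & preimage of the largest normal Lie product in $Y/O_p(Y)$ & Definition~\ref{D:good}\\
\hline
good & Sylow in its normal closure $G$, with $G/O_p(G)$ a Lie product & Definition~\ref{D:good}\\
\hline
\end{tabular}
\end{center}

\section{Quartic action}\label{S:quartic}

The next result belongs to a line of work on minimal polynomials begun by Hall
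and Higman \cite{HH}; the case of cyclic Sylow subgroups was studied in detail
by Zalesskii \cite{Zalesskii}. We give a direct proof of what we need. Its last
step adapts a tensor product argument of Feit \cite{Feit}.

\begin{proposition}\label{P:quartic}
Let $G$ be a Lie-free finite group, $k$ a field of characteristic $p$, and $V$ a
finite dimensional $kG$-module. If $x\in G$ is a $p$-element with $V(x-1)^4=0$,
then $x$ acts trivially on each composition factor of $V$.
\end{proposition}

\begin{proof}
Take a counterexample with $|G|$ minimal. We may assume that $k$ is
algebraically closed and that $V$ is faithful and irreducible. Then $O_p(G)=1$
and $x$ has order $p$. By minimality and \cite[Theorem~B]{HH}, respectively,
\begin{itemize}
\item[(i)] $x\in O_p(X)$ for each proper Lie-free subgroup $X$ containing $x$;
\item[(ii)] $x$ centralizes each $p'$-subgroup that it normalizes.
\end{itemize}
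By (ii), $x$ centralizes $F(G)$. It also normalizes each component, as otherwise
it would act nontrivially on the product of the $\gen{x}$-conjugates of a Sylow
$2$-subgroup of that component. So by (i) and (ii), $G=K\gen{x}$ with $K$
quasisimple of order divisible by $p$, and $C_G(K)=Z(K)$ is a central
$p'$-subgroup of $G$. Properties (i) and (ii) pass to $\ov G=G/Z(K)$.

\step{1} We show that a Sylow $p$-subgroup $P$ of $G$ containing $x$ is cyclic
and normal in $N_G(\gen{x})$.

We work in $\ov G$. Suppose first that $\ov K$ is alternating. If $x$ has two or
more $p$-cycles, then it acts nontrivially on a subgroup of order $2^{p-1}$,
contrary to (ii). So $x$ is a $p$-cycle, and $\ov K\cong A_p$ by (i).

If $\ov K$ is sporadic or ${}^2F_4(2)'$, then $|P|=p$ unless $\ov K$ is $J_4$
with $p=11$, or the Monster with $p\in\{11,13\}$ \cite[Table~5.3]{GLS3}. In
$J_4$, each element of order $11$ lies in an involution centralizer, which has
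characteristic $2$. This contradicts (ii). In the Monster, each subgroup of
order $p$ has a conjugate in $C_{11}\times M_{12}$ or $C_{13}\times PSL_3(3)$
which is not central in that group. This contradicts (i).

Finally, let $\ov K$ be of Lie type in characteristic $r\neq p$. By (ii) and the
Borel--Tits theorem \cite[3.1.3, 3.1.4]{GLS3}, $x$ normalizes no nontrivial
$r$-subgroup of $\ov K$. So $x$ is not a field automorphism, and hence it is
inner-diagonal \cite[4.9.1]{GLS3}. Thus $x\in\mathbf G^\sigma$ for an adjoint
simple algebraic group $\mathbf G$ with Steinberg endomorphism $\sigma$, and
the connected centralizer $\mathbf T$ of $x$ is a maximal torus.

Suppose that $\mathbf T^\sigma$ contains $C_p\times C_p$. Then some element $y$
of order $p$ in $\mathbf T^\sigma$ lies in the kernel of a root. So
$L=O^{r'}(C_{\ov K}(y))$ is a nontrivial central product of groups of Lie type in
characteristic $r$ \cite[4.2.2]{GLS3}. It is Lie-free and normalized by $x$, so
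$[L,x]\leq O_p(L)\leq Z(L)$ by (i). As $L$ is generated by $r$-elements, $x$
centralizes $L$, a contradiction. Hence $\mathbf T^\sigma$ has a cyclic Sylow
$p$-subgroup, and Step~1 follows unless $p$ divides
$|C_{\mathbf G^\sigma}(x):\mathbf T^\sigma|$.

In the remaining case, $\mathbf G^\sigma=PGL_n^\epsilon(s)$ with $p$ dividing both
$n$ and $s-\epsilon$. As $x$ is regular of order $p$, we have $n=p$, and a
preimage of $x$ in $GL_p^\epsilon(s)$ has characteristic polynomial $X^p-c$ for
some central element $c$. Let $C$ be a cyclic torus of order $s^p-\epsilon$ in
$GL_p^\epsilon(s)$, and let $g$ generate its normalizer modulo $C$. For $u\in C$,
the element $(gu)^p$ is $g^p$ times the norm of $u$, so it takes each value in
the center. Hence some $gu$ has characteristic polynomial $X^p-c$, and $x$ is
conjugate to its image. This image centralizes only $p$ elements in the image
of $C$. The latter has order $(s^p-\epsilon)/(s-\epsilon)$, which is greater
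than $p$ and not divisible by $p^2$. This contradicts (ii).

\step{2} We derive the final contradiction.

By Step~1, $G=K$, and distinct conjugates of $P$ meet trivially. Put $N=N_G(P)$
and $M=\End_k(V)$. Then $M(x-1)^7=0$, so the sum of the elements of $P$
annihilates $M$. By the Mackey formula, the trace from $N$ to $G$ is therefore
the identity on $C_M(N)$. So $C_M(N)=C_M(G)=k$. Moreover, neither $V$ nor $M$
has a nonzero projective summand on restriction to $N$. By the Green
correspondence, their indecomposable summands remain indecomposable on $N$. An
indecomposable $kN$-module is a summand of a module induced from a single Jordan
block of $P$, so it restricts to $P$ as a multiple of that block. Write $J_d$
for the block of size $d$, and write $V|_P=eJ_d$.

Choose a generator $t$ of the radical of $kP$ which spans a line invariant under
a complement to $P$ in $N$. Then $t^{p-1}$ is central and nilpotent in $kN$, and
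so it annihilates $V$. Hence $d<p$. It follows that $|P|=p$ and $2\leq d\leq 4$.
Now
\[
M|_P=e^2(J_1\oplus J_3\oplus\dots\oplus J_{2d-1}),
\]
so $M=M_1\oplus M_3\oplus\dots\oplus M_{2d-1}$ as a $kG$-module, with
$M_i|_P=e^2J_i$. The conjugates of $x$ generate $G$, so $G$ centralizes $M_1$,
and $e=1$. Thus $M_3$ is a nontrivial self-dual module of dimension $3$. It is
irreducible and orthogonal, or it has a composition factor of dimension $2$. In
either case $K/Z(K)$ embeds in $PGL_2(k)$. By Dickson's theorem
$K/Z(K)\cong PSL_2(p^n)$ for some $n$, whereas $G$ is Lie-free.
\end{proof}

\section{Overgroups of a Sylow subgroup}\label{S:groups}

In this section $Y$ is a finite group and $T\in\Syl_p(Y)$.

\begin{lemma}\label{L:good}
Let $A\leq T$ be good in $Y$.
\begin{itemize}
\item[(a)] If $A\leq X\leq Y$, then $A$ is good in $X$. If $X$ is also Lie-free,
then $A\norm X$.
\item[(b)] If $X_i$ is a rank one subgroup over $A$, then $P=\gen{X_i,T}$ is
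minimal parabolic and $T\cap O^p(P)\leq A$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\gen{A^X}=O^{p'}(X\cap\gen{A^Y})$, so (a) follows from (L1) and (L2).
In (b), $P=X_JT$, where $J$ is the $T$-orbit of $i$. By (L2), each proper
overgroup of $T$ in $P$ normalizes $A$.
\end{proof}

\begin{lemma}\label{L:inner}
Let $A\norm T$. Assume that $A\leq O_p(P)$ for each $p$-irreducible Lie-free $P$
with $T\leq P\leq Y$. Then $A\leq Y^\circ$.
\end{lemma}

\begin{proof}
We may assume that $O_p(Y)=1$. Let $R$ be a $T$-invariant subgroup with
$T\cap R\norm R$. Each minimal parabolic overgroup $P$ of $T$ in $RT$ is
Lie-free, so $[A,P\cap R]\leq T\cap R$. The groups $P\cap R$ and $N_R(T)$
generate $R$. Hence $[A,R]\leq T\cap R$.

Put $U=T\cap Y^\circ$. Taking $R=F(Y)$ shows that $A$ centralizes $F(Y)$. Taking
$R=N_{Y^\circ}(U)$ and using (L4) gives $A\leq UC_T(Y^\circ)$. Next let $R$ be the
product of a $T$-orbit of components outside $Y^\circ$. Either $[R,T]=1$, or $RT$
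is $p$-irreducible and Lie-free. In both cases $[A,R]=1$. So if $a=uc\in A$ with
$u\in U$ and $c\in C_T(Y^\circ)$, then $c$ centralizes $F^*(Y)$, and $c=1$.
\end{proof}

\begin{lemma}\label{L:criterion}
Let $A$ be as in Lemma~\ref{L:inner}. Assume also that $A\norm N_Y(T)$, and that
$A\in\Syl_p(\gen{A^P})$ for each minimal parabolic $P$ with $T\leq P\leq Y$.
Then $A$ is good in $Y$.
\end{lemma}

\begin{proof}
Put $T_0=T\cap Y^\circ$ and $R=O_p(Y)$, so that $A\leq T_0$. If $P\leq N_Y(T_0)$
is a minimal parabolic overgroup of $T$, then $\gen{A^P}\leq T_0$, so $A\norm P$.
Hence $A\norm N_Y(T_0)$, and $\gen{A^Y}=\gen{A^{Y^\circ}}$ by the Frattini
argument.

Let $X_i$ be the rank one subgroups over $T_0$, and put $L_i=O^p(X_i)$. Apply
the hypothesis to the minimal parabolic group $\gen{X_i,T}$. It shows that $X_i$
normalizes $A\cap R$, and that either $X_i$ normalizes $A$ or
$T_0\cap L_i\leq A$. In the first case $A\leq O_p(X_i)$. So by (L3), the nodes in
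the second case form a union of connected components of the diagram. Let $L$ be
generated by the corresponding groups $L_i$. Then $LR/R$ is a product of
components, $L=O^p(LR)\norm Y^\circ$, and $L\leq\gen{A^{Y^\circ}}$. Each $X_i$
normalizes $AL$, so $AL=\gen{A^Y}$.

As $[R,A]\leq A\cap R\norm Y^\circ$, the perfect group $L$ centralizes
$R/(A\cap R)$. By the statement on Schur multipliers in (L1), $L\cap R\leq A$.
Also $A\cap L$ covers a Sylow subgroup of $LR/R$ by (L1). Thus $A\in\Syl_p(AL)$.
Finally, $ALR/R$ is a normal subgroup of $Y^\circ/R$ generated by $p$-elements,
so it is a Lie product.
\end{proof}

\begin{lemma}\label{L:generation}
The system $\F_T(Y)$ is generated by the systems $\F_T(P)$, where $P$ runs over
the overgroups of $T$ in $Y$ which are Lie-free or minimal parabolic.
\end{lemma}

\begin{proof}
Assume that $Y$ is neither Lie-free nor minimal parabolic. By induction, it
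suffices to show that the proper overgroups of $T$ generate $\F_T(Y)$. Fix
$D\leq T$ and $g\in Y$ with $D^g\leq T$.

We are done if $Y=NY_1$ with $N\norm Y$, $NT<Y$ and $T\leq Y_1<Y$. Indeed, write
$g=ny$ with $n\in N$ and $y\in Y_1$. Then $D^n$ lies in
$ND\cap Y_1=(N\cap Y_1)D$, which has $(N\cap T)D$ as a Sylow subgroup. So after
multiplying $n$ by an element of $N\cap Y_1$, we have $D^n\leq T$.

Let $N/N_0$ be a chief factor of $Y$ which is a Lie product. By the previous
paragraph and the Frattini argument, we may assume that $Y=NT$. Suppose that $T$
is transitive on the nodes of $N/N_0$, and put $C=C_Y(N/N_0)$. Then $Y/C$ is
minimal parabolic by Lemma~\ref{L:good}(b). As $Y$ is not, some maximal overgroup
$Y_1$ of $T$ does not contain $C$. The previous paragraph applies to $Y=CY_1$.

Suppose then that $T$ has at least two orbits on the nodes. The group $Y$ acts on
the building of $N/N_0$, and $T$ fixes a chamber $c$. For each $T$-orbit $J$ of
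nodes, the stabilizer $Y_J$ of the $J$-residue of $c$ is a proper subgroup
containing the stabilizer of $c$. Let $d\neq c$ be a chamber fixed by $D$. The
nodes which begin a minimal gallery from $d$ to $c$ form a $D$-invariant set. If
$J_0$ is a $D$-orbit in this set, then the projection of $c$ to the
$J_0$-residue of $d$ is fixed by $D$ and is closer to $c$ than $d$ is.

Hence there are $D$-fixed chambers $c=c_0,\dots,c_n=cg^{-1}$, with $n\geq1$, such
that consecutive ones lie in a residue whose type is a $T$-orbit. By Sylow's
theorem there are $g_k\in Y$ with $c_kg_k=c$ and $D^{g_k}\leq T$, where $g_0=1$
and $g_n=g$. Each $g_{k-1}^{-1}g_k$ lies in some $Y_J$, as required.
\end{proof}

The last two lemmas concern pushing up. In the first, $J_o$ denotes the Thompson
subgroup generated by the abelian subgroups of largest order.

\begin{lemma}\label{L:pushup}
Assume that $Y$ has characteristic $p$.
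\begin{itemize}
\item[(a)] Let $Y$ be Lie-free, let $Q$ be a normal $p$-subgroup, and put
$D=QC_T(Q)$. Then the preimage in $D$ of $Z(J_o(D/Q))$ is normal in $Y$. In
particular, the largest characteristic subgroup of $T$ which is normal in $Y$
contains its centralizer in $T$.
\item[(b)] Let $Y$ be minimal parabolic with no $SL_2$-block, and let
$T\cap O^p(Y)\leq T_1\norm T$. Then the largest characteristic subgroup $Q$ of
$T_1$ which is normal in $Y$ satisfies $[Q,O^p(Y)]\neq1$ and $C_{T_1}(Q)\leq Q$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{(a)}: By coprime action, $QC_Y(Q)/Q$ has characteristic $p$. It is
$p$-stable by Proposition~\ref{P:quartic} and has $D/Q$ as a Sylow subgroup. Now
apply Glauberman's $ZJ$-theorem \cite{Glauberman} and the Frattini argument.

\textbf{(b)}: Put $L=O^p(Y)$, so that $LT_1\norm Y$ has Sylow subgroup $T_1$.
Suppose that $[Q,L]=1$. Then $Y/Q$ and $LT_1/Q$ have characteristic $p$. The
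normalizer in $Y/Q$ of a nontrivial characteristic subgroup of $T_1/Q$ is a
proper overgroup of $T/Q$. So all these normalizers lie in one maximal subgroup,
which does not contain $LQ/Q$. By Theorem~\ref{T:CGT}, $LT_1/Q$ has an
$SL_2$-block $K/Q$. As $O^p(K)\leq L$ centralizes $Q$, it is an $SL_2$-block of
$Y$, a contradiction. Thus $[Q,L]\neq1$, and $C_T(Q)\leq O_p(Y)$ by
$p$-irreducibility. Therefore $C_{T_1}(Q)=C_{O_p(LT_1)}(Q)$ is normal in $Y$ and
characteristic in $T_1$, so it lies in $Q$.
\end{proof}

\begin{lemma}\label{L:block}
Assume that $Y$ has characteristic $p$, and let $P$ be a minimal parabolic
overgroup of $T$ with $O_p(P)=O_p(Y)$. Then each $SL_2$-block $K$ of $P$ is an
$SL_2$-block of $Y$.
\end{lemma}

\begin{proof}
Put $R=O_p(Y)$ and $U=T\cap K$. As $K=O^p(KR)$, we have $[R,K]\leq O_p(K)$, and
so $[R,U;4]=1$. By Proposition~\ref{P:quartic}, $U\leq O_p(X)$ for each Lie-free
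overgroup $X$ of $T$. Lemma~\ref{L:inner} applied to $\gen{U^T}$ gives
$K=\gen{U^K}\leq Y^\circ$. On the other hand $O_p(P\cap Y^\circ)=R$, so
$Y^\circ\leq P$ by (L1) and (L2). Hence $K$ is subnormal in $Y^\circ$, and so in
$Y$.
\end{proof}

\section{The amalgam and the proof of Theorem~\ref{T:amalgam}}\label{S:amalgam}

Throughout this section we assume the hypotheses of Theorem~\ref{T:amalgam}.

\begin{notation}
The group $G=P_1*_SP_2$ acts on its coset tree. A vertex $\delta$ has \emph{type
$i$} if its stabilizer $G_\delta$ is the stabilizer of a coset of $P_i$. Write
$d$ for the distance and $\sim$ for adjacency, and put
\[
Q_\delta=O_p(G_\delta),\quad L_\delta=O^p(G_\delta),\quad
Z_\delta=\gen{\Omega_1(Z(T))\mid T\in\Syl_p(G_\delta)}.
\]
Let $\alpha\sim\beta$ be the vertices $P_1$ and $P_2$, and put $U=S\cap L_\alpha$.
\end{notation}

An edge stabilizer $G_{\gamma\delta}$ is a Sylow subgroup of both $G_\gamma$ and
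$G_\delta$, and none of its nontrivial subgroups is normal in both. The group
$Q_\delta$ fixes each neighbor of $\delta$, the intersection of all the
$Q_\delta$ is trivial, and $Z_\delta\leq\Omega_1(Z(Q_\delta))$. Since
$[Q_\alpha,L_\alpha]\leq U$, the second assertion of Theorem~\ref{T:amalgam}
holds if $U\leq Q_\beta$.

\begin{lemma}\label{L:stable}
Let $\mu$ have type $2$, and let $V$ be a normal $p$-subgroup of $G_\mu$ with
$[V,L_\mu]\neq1$. If $X$ is a $p$-subgroup of $G_\mu$ with $[V,X;4]=1$, then
$X\leq Q_\mu$.
\end{lemma}

\begin{proof}
By Proposition~\ref{P:quartic}, $X$ centralizes a chief factor in $V$ which
$L_\mu$ does not centralize. Now use $p$-irreducibility.
\end{proof}

\begin{lemma}\label{L:offender}
Let $W$ be an elementary abelian normal $p$-subgroup of $G_\alpha$ with
$[W,L_\alpha]\neq1$. Let $X\nleq Q_\alpha$ be an elementary abelian $p$-subgroup
of $G_\alpha$ with $|W:C_W(X)|\leq|X:X\cap Q_\alpha|$. Then $L_\alpha$ has a
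quotient $SL_2(q)$, and $[W,U;4]=1$.
\end{lemma}

\begin{proof}
Let $\widetilde W$ be the direct sum of those factors in a $G_\alpha$-chief
series of $W$ which are not centralized by $L_\alpha$. Then $Q_\alpha$ is a Sylow
subgroup of $C_{G_\alpha}(\widetilde W)$, and Theorem~\ref{T:FF} applies to the
action on $\widetilde W$. So $\widetilde W$ is a single chief factor $W_2/W_1$,
on which $U$ acts quadratically. As $[W,L_\alpha]\leq W_2$ and
$[W_1,L_\alpha]=1$, the lemma follows.
\end{proof}

\begin{lemma}\label{L:adjacent}
Let $V$ be a normal $p$-subgroup of $G_\beta$ of class at most $2$, with
$[V,L_\beta]\neq1$ and $V\nleq Q_\alpha$. Then
$[Q_\alpha,L_\alpha]\leq\gen{(V\cap Q_\alpha)^{G_\alpha}}\leq Q_\beta$.
\end{lemma}

\begin{proof}
The first inclusion holds because $[Q_\alpha,V]\leq V\cap Q_\alpha$ and
$L_\alpha\leq\gen{V^{G_\alpha}}$. Let $g\in G_\alpha$ and $X=V^g\cap Q_\alpha$.
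Then $[V,X]\leq Q_\alpha$, which normalizes $V^g$. So $[V,X,X]\leq V^g$ and
$[V,X;4]=1$. By Lemma~\ref{L:stable}, $X\leq Q_\beta$.
\end{proof}

\begin{lemma}\label{L:central}
Theorem~\ref{T:amalgam} holds if $[Z_\alpha,L_\alpha]=1$.
\end{lemma}

\begin{proof}
Here $\Omega_1(Z(S))\norm G_\alpha$, so $[Z_\beta,L_\beta]\neq1$. Choose $\gamma$
of type $2$ and $\delta$ with $Z_\gamma\nleq Q_\delta$ such that
$b=d(\gamma,\delta)$ is minimal. Then $Z_\gamma\leq G_\delta$. If $\delta$ had
type $2$, then also $Z_\delta\leq G_\gamma$, so $[Z_\delta,Z_\gamma,Z_\gamma]=1$,
contrary to Lemma~\ref{L:stable}. Hence $\delta$ has type $1$ and $b$ is odd.

Suppose that $b=1$. By Lemma~\ref{L:adjacent} with $V=Z_\beta$, the group
$[Q_\alpha,L_\alpha]$ is centralized by $Z_\beta$. It is then centralized by
$L_\alpha\leq\gen{Z_\beta^{G_\alpha}}$, which is impossible as $G_\alpha$ has
characteristic $p$.

So $b\geq3$. For $\lambda$ of type $1$, the group
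$W_\lambda=\gen{Z_\mu\mid\mu\sim\lambda}$ is elementary abelian, and
$[W_\lambda,L_\lambda]\neq1$. Let $\lambda$ be the neighbor of $\gamma$ on the
path to $\delta$. By the minimality of $b$, we have $W_\lambda\leq G_\delta$ and
$W_\delta\leq G_\lambda$. So $W_\delta\cap Q_\lambda$ acts quadratically on
$Z_\mu$ for each $\mu\sim\lambda$. By Lemma~\ref{L:stable}, it lies in each such
$Q_\mu$, and hence centralizes $W_\lambda$. In the same way,
$W_\lambda\cap Q_\delta$ centralizes $W_\delta$. Also $W_\lambda\nleq Q_\delta$.
Comparing $|W_\lambda:W_\lambda\cap Q_\delta|$ with
$|W_\delta:W_\delta\cap Q_\lambda|$, we see that the hypothesis of
Lemma~\ref{L:offender} holds for a conjugate of $(W_\lambda,W_\delta)$ or of
$(W_\delta,W_\lambda)$. Thus $L_\alpha$ has a quotient $SL_2(q)$ and
$[W_\alpha,U;4]=1$. As $Z_\beta\leq W_\alpha$, Lemma~\ref{L:stable} gives
$U\leq Q_\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:amalgam}]
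By Lemma~\ref{L:central}, we may assume that $[Z_\alpha,L_\alpha]\neq1$. So for
$\lambda$ of type $1$, each $p$-subgroup of $G_\lambda$ centralizing $Z_\lambda$
lies in $Q_\lambda$. For $\mu$ of type $2$, put
$V_\mu=\gen{Z_\lambda\mid\lambda\sim\mu}$, and note that $[V_\mu,L_\mu]\neq1$.
Let $b$ now be the least distance $d(\gamma,\delta)$ with $\gamma$ of type $1$
and $Z_\gamma\nleq Q_\delta$. Call a pair $(\gamma,\delta)$ attaining this
minimum \emph{critical}. If $b\geq2$ then $V_\mu\leq Q_\mu$, and if $b\geq3$
then $V_\mu$ is elementary abelian.

\step{1} We determine the modules $Z_\lambda$.

Let $(\gamma,\delta)$ be critical, and suppose that $\delta$ has type $2$. If
$b=1$, then $[Q_\delta,Z_\gamma,Z_\gamma]=1$. If $b\geq3$ and $\mu$ is the
neighbor of $\gamma$ on the path to $\delta$, then $V_\mu$ and $V_\delta$
normalize each other, so $[V_\delta,Z_\gamma,Z_\gamma]=1$. Both cases contradict
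Lemma~\ref{L:stable}. So $\delta$ has type $1$ and $b$ is even.

The groups $Z_\gamma$ and $Z_\delta$ normalize each other and do not commute, and
we have $C_{Z_\gamma}(Z_\delta)=Z_\gamma\cap Q_\delta$ and
$C_{Z_\delta}(Z_\gamma)=Z_\delta\cap Q_\gamma$. So one of them satisfies the
inequality of Theorem~\ref{T:FF} on the other. For $\lambda$ of type $1$, put
$\ov G_\lambda=G_\lambda/C_{G_\lambda}(Z_\lambda)$. Then $O_p(\ov G_\lambda)=1$
by the definition of $Z_\lambda$. Hence $\ov L_\lambda=K_1\times\dots\times K_m$
with $K_i\cong SL_2(q)$, which proves the first assertion of the theorem.

Call the natural modules $[Z_\lambda,K_i]$ the \emph{summands} of $Z_\lambda$.
For a summand $Y$ and a vertex $\mu\sim\lambda$, the group
$\ell(Y,\mu)=[Y,G_{\lambda\mu}\cap L_\lambda]$ is an $\FF_q$-line in $Y$. A
$p$-element of $\ov G_\lambda$ outside $\ov L_\lambda$ either moves a summand or
acts on one as a semilinear map which is not linear. So it has a Jordan block of
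size at least $p$. This gives the following.
\begin{itemize}
\item[($*$)] Let $X\leq G_{\lambda\mu}$ be generated by elements $x$ with
$[Z_\lambda,x;4]=1$. Then $\ov X\leq\ov L_\lambda$ and $[Z_\lambda,X,X]=1$, and
$[Y,X]$ is $1$ or $\ell(Y,\mu)$ for each summand $Y$.
\end{itemize}

\step{2} The theorem holds if $b=2$.

Here $V_\beta\nleq Q_\alpha$. The abelian groups $Z_\lambda$ with
$\lambda\sim\beta$ are normal in $V_\beta$. So $[Z_\lambda,V_\beta,V_\beta]=1$ by
($*$), and $V_\beta$ has class at most $2$. Now Lemma~\ref{L:adjacent} applies.

Assume from now on that $b\geq4$, and put $Z^0=[Z_\alpha,U]$. This is the direct
product of the lines $\ell(Y,\beta)$ over the summands $Y$ of $Z_\alpha$.

\step{3} The theorem holds if $[Z^0,L_\beta]\neq1$.

For a $p$-group $R$, let $\A(R)$ be the set of its elementary abelian subgroups
of largest order. If $E\in\A(S)$ and $W\norm S$ is elementary abelian, then
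$|W:C_W(E)|\leq|E:C_E(W)|$. So Theorem~\ref{T:FF} shows that each $E\in\A(S)$
centralizes $Z^0$, and that $Z_\alpha(E\cap Q_\alpha)\in\A(S)$. In particular,
$\A(Q_\alpha)\subseteq\A(S)$.

Put $V=\gen{(Z^0)^{G_\beta}}\leq V_\beta$. Suppose that some member of $\A(S)$
does not centralize $V$. By the replacement theorem \cite[Section~9.2]{KS}, there
is $E\in\A(S)$ with $[V,E]\neq1=[V,E,E]$. Then $E\leq Q_\beta$ by
Lemma~\ref{L:stable}. So all $G_\beta$-conjugates of $E$ lie in $\A(S)$ and
centralize $Z^0$, whence $[V,E]=1$, a contradiction. Thus each member of $\A(S)$
centralizes $V$. Consequently it contains $V$ and lies in $Q_\beta$.

It follows that $\gen{\A(S)}\norm G_\beta$, so some $E\in\A(S)$ is not contained
in $Q_\alpha$. Let $W$ be the intersection of the members of $\A(Q_\alpha)$. Then
$VZ_\alpha\leq W\norm G_\alpha$, and $W\leq Z_\alpha(E\cap Q_\alpha)$ is
centralized by $E\cap Q_\alpha$. By Lemma~\ref{L:offender}, $[W,U;4]=1$. Hence
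$U\leq Q_\beta$ by Lemma~\ref{L:stable} applied to $V$.

\step{4} We show that $[Z^0,L_\beta]=1$ is impossible.

In this case $G_\beta=L_\beta S$ permutes the lines $\ell(Y,\beta)$. So for $\mu$
of type $2$, the set
\[
\C_\mu=\{\ell(Y,\mu)\mid Y\text{ a summand of }Z_\lambda\}
\]
does not depend on the choice of $\lambda\sim\mu$. The product of its members is
direct, so a group of order $q^2$ contains at most two of them.

Let $\delta_0,\dots,\delta_b$ be the path joining a critical pair. Choose a
summand $Y$ of $Z_{\delta_b}$ not centralized by $Z_{\delta_0}$. By ($*$),
\begin{equation}\label{E:line}
\ell(Y,\delta_{b-1})=[Y,Z_{\delta_0}]\leq Z_{\delta_0}.
\end{equation}
Each summand of $Z_{\delta_0}$ has $q+1>3$ lines, and $L_{\delta_0}$ is
transitive on the choices of one line in each summand. So there is
$\mu\sim\delta_0$ such that $\C_\mu$ is disjoint from
$\C_{\delta_1}\cup\C_{\delta_{b-3}}$. The stabilizer of $\C_\mu$ in $G_{\delta_0}$
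is maximal by (L2), so it is the unique maximal overgroup of $G_{\delta_0\mu}$.
By ($*$), $Y$ induces nontrivial transvections on some summand of $Z_{\delta_0}$,
and their fixed line belongs to $\C_{\delta_1}$. Thus $Y$ does not stabilize
$\C_\mu$, and
\begin{equation}\label{E:generate}
G_{\delta_0}=\gen{G_{\delta_0\mu},Y}.
\end{equation}

If $Z_\lambda\nleq Q_{\delta_{b-2}}$ for some $\lambda\sim\mu$, then
$(\lambda,\delta_{b-2})$ is critical. Some summand of $Z_\lambda$ then fails to
commute with some summand of $Z_{\delta_{b-2}}$. By ($*$), their commutator
belongs to $\C_\mu\cap\C_{\delta_{b-3}}$, which is empty. Hence
$V_\mu\leq Q_{\delta_{b-2}}\leq G_{\delta_{b-1}}$.

As $V_{\delta_{b-1}}\leq G_{\delta_0}$ and $V_\mu\leq Q_{\delta_0}$, we have
$[V_{\delta_{b-1}},V_\mu]\leq Q_{\delta_0}\leq G_\mu$. Therefore
$[V_{\delta_{b-1}},V_\mu;3]=1$, and Lemma~\ref{L:stable} gives
$V_\mu\leq Q_{\delta_{b-1}}\leq G_{\delta_b}$. Now ($*$) and \eqref{E:line} yield
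$[Y,V_\mu]\leq Z_{\delta_0}\leq V_\mu$. By \eqref{E:generate}, $V_\mu$ is normal
in both $G_{\delta_0}$ and $G_\mu$. This is the final contradiction.
\end{proof}

\section{A strongly closed subgroup}\label{S:closed}

From now on, $\F$ is a saturated fusion system over the $p$-group $S$, and $\L$
is a centric linking locality for $\F$.

\begin{notation}\label{N:A}
Let $\mathcal P$ be the set of $p$-irreducible Lie-free parabolic subgroups of
$\L$. Put $A=S\cap\bigcap_{P\in\mathcal P}O_p(P)$.
\end{notation}

The first result about $A$ needs no assumption on generalized pearls.

\begin{proposition}\label{P:A}
The subgroup $A$ is centric, contains each abelian normal subgroup of $S$, and is
good in each parabolic subgroup of $\L$.
\end{proposition}

\begin{proof}
The group $N_\L(S)$ permutes $\mathcal P$, so it normalizes $A$. An abelian
normal subgroup of $S$ acts quadratically on $O_p(P)$ for each $P\in\mathcal P$,
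so it lies in $A$ by Proposition~\ref{P:quartic}. Hence $C_S(A)\leq A$, and $A$
is centric. By Lemma~\ref{L:inner}, $A\leq M^\circ$ for each parabolic subgroup
$M$. By Lemma~\ref{L:criterion}, it remains to prove that
\begin{equation}\label{E:key}
S\cap\gen{A^{P_1}}\leq O_p(P_2)
\end{equation}
whenever $P_2\in\mathcal P$ and $P_1$ is a parabolic subgroup of $\L$ which is a
minimal parabolic group. Put $L_i=O^p(P_i)$.

\step{1} We show that one of the following holds:
\begin{itemize}
\item[(1)] $P_1$ and $P_2$ lie in a common parabolic subgroup $M$;
\item[(2)] $S\cap L_1\leq O_p(P_2)$; or
\item[(3)] $[O_p(P_1),L_1]\leq O_p(P_2)$, and $L_1$ has a quotient $SL_2(q)$.
\end{itemize}

Let $Q$ be the largest subgroup of $S$ normal in both $P_1$ and $P_2$. If
$[Q,L_1]\neq1$, then $C_S(Q)\leq O_p(P_1)$, so $QC_S(Q)\norm P_1$. By
Lemma~\ref{L:pushup}(a) and the maximality of $Q$, we get $C_S(Q)\leq Q$. So $Q$
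is centric and (1) holds with $M=N_\L(Q)$. If $[Q,L_1]=1\neq[Q,L_2]$, then
$S\cap L_1\leq C_S(Q)\leq O_p(P_2)$. If $L_1$ and $L_2$ both centralize $Q$, then
$P_1/Q$ and $P_2/Q$ have characteristic $p$, and Theorem~\ref{T:amalgam} gives
(3).

\step{2} We prove \eqref{E:key}.

In case (1), $\gen{A^{P_1}}\leq M^\circ$, and $S\cap M^\circ\norm P_2$ by
Lemma~\ref{L:good}(a). In case (2), use $\gen{A^{P_1}}\leq AL_1$. In case (3), if
$A\leq O_p(P_1)$, then $\gen{A^{P_1}}=A[A,L_1]\leq O_p(P_2)$. This already shows
that $A\norm P_1$ whenever $A\leq O_p(P_1)$. So $A$ is normal in each parabolic
subgroup $M$ with $A\leq O_p(M)$.

It remains to treat case (3) when $A\nleq R:=O_p(P_1)$. As $A\leq P_1^\circ$, we
have $P_1^\circ=L_1R$, and $P_1^\circ/R$ is a central product of groups
$(P)SL_2(q)$ permuted transitively by $S$. Put $T_0=S\cap P_1^\circ$. By the
previous paragraph, $N_{P_1}(T_0)$ normalizes $A$. As a module for
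$N_{L_1}(T_0)$, the group $T_0/R$ is a sum of pairwise nonisomorphic nontrivial
irreducible modules, which $S$ permutes transitively. Hence
$[A,N_{L_1}(T_0)]\leq A\cap L_1$ covers $T_0/R$. Also $L_1\cap R=[R,L_1]$ by
(L1). Therefore $S\cap L_1\leq A[R,L_1]\leq O_p(P_2)$, and we are in case (2).
\end{proof}

We assume the following for the rest of the proof of Theorem~\ref{T:main}.

\begin{hypothesis}\label{H:nopearl}
The system $\F$ has no generalized pearl.
\end{hypothesis}

\begin{lemma}\label{L:push}
Let $D$ be centric and fully normalized, put $T=N_S(D)$, and let
$T\leq P\leq N_\L(D)$. Put $R=O_p(P)$.
\begin{itemize}
\item[(a)] If $P$ is minimal parabolic and $T\in\Syl_p(N_\L(R))$, then $P$ has no
$SL_2$-block.
\item[(b)] If $T<S$ and $P$ is Lie-free or minimal parabolic, then there is a
centric subgroup $D'\leq T$ with $P\leq N_\L(D')$ and $T\notin\Syl_p(N_\L(D'))$.
\end{itemize}
\end{lemma}

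\begin{proof}
As $D\leq R$, the subgroup $R$ is centric. If $T\notin\Syl_p(N_\L(R))$, then
$D'=R$ satisfies (b). So assume that $T\in\Syl_p(N_\L(R))$. Then $R$ is fully
normalized. It is also radical, as $O_p(N_\L(R))\leq O_p(P)$. Now (a) follows
from Lemma~\ref{L:block} and Hypothesis~\ref{H:nopearl}.

In (b), Lemma~\ref{L:pushup} gives a characteristic subgroup $Q$ of $T$ with
$Q\norm P$ and $C_T(Q)\leq Q$. As $N_S(Q)\geq N_S(T)>T$, it suffices to show that
$Q$ is centric. Choose $f\in\L$ with $N_S(Q)^f\leq S$ and $Q^f$ fully normalized,
and put $C=C_S(Q^f)$. Then $R^f$ normalizes $C$, and $N_S(R^f)=T^f$. So
$N_C(R^f)\leq Q^f\leq R^f$. It follows that $C\leq R^f$, and then that
$C\leq Q^f$.
\end{proof}

\begin{proposition}\label{P:closed}
The following hold.
\begin{itemize}
\item[(a)] $\F$ is generated by the systems $\F_S(M)$ with $M$ parabolic in $\L$.
\item[(b)] $A$ is strongly closed in $\F$.
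\item[(c)] $A$ is good in $N_\L(D)$ for each centric subgroup $D$ normalized by
$A$.
\end{itemize}
\end{proposition}

\begin{proof}
\textbf{(a)}: Let $\F_0$ be the subsystem so generated. If $\F_0\neq\F$, then by
Alperin's fusion theorem there is a fully normalized centric $D$ with
$N_\F(D)\nleq\F_0$. Choose $D$ with $T=N_S(D)$ of largest order, so $T<S$. By
Alperin's theorem again, each morphism of $\F$ defined on $T$ lies in $\F_0$.

Let $P$ be a Lie-free or minimal parabolic overgroup of $T$ in $N_\L(D)$, and
take $D'$ as in Lemma~\ref{L:push}(b). Choose $f\in\L$ with $N_S(D')^f\leq S$ and
$(D')^f$ fully normalized. By the choice of $D$, we have
$\F_{T^f}(P^f)\leq N_\F((D')^f)\leq\F_0$. Conjugation by $f$ on $T$ lies in
$\F_0$, so $\F_T(P)\leq\F_0$. Lemma~\ref{L:generation} now gives
$N_\F(D)\leq\F_0$, a contradiction.

\textbf{(b)}: This follows from (a) and Proposition~\ref{P:A}, since a Sylow
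subgroup of a normal subgroup is strongly closed.

\textbf{(c)}: We use downward induction on the $p$-part of $|N_\L(D)|$. By (b),
we may conjugate so that $D$ is fully normalized. Put $T=N_S(D)$. If $T=S$, apply
Proposition~\ref{P:A}. Otherwise, by Lemma~\ref{L:push}(b), induction and
Lemma~\ref{L:good}(a), $A$ is good in each Lie-free or minimal parabolic
overgroup of $T$ in $N_\L(D)$, and it is normal in the Lie-free ones. So
Lemma~\ref{L:criterion} applies.
\end{proof}

\section{The Coxeter diagram}\label{S:coxeter}

We continue with Notation~\ref{N:A} and Hypothesis~\ref{H:nopearl}.

\begin{notation}\label{N:nodes}
Let $X_i$ ($i\in I$) be the distinct subgroups of $\L$ which occur as rank one
subgroups over $A$ of parabolic subgroups. Put
\[
Q_i=O_p(X_i),\quad L_i=O^p(X_i),\quad U_i=A\cap L_i,\quad N=N_\L(A),
\]
and let $B\leq N$ be generated by $A$ and the groups $N_{X_i}(A)$.
\end{notation}

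Each $X_i$ is minimal parabolic. Moreover $[Q_i,L_i]\neq1$. Indeed, if $X_i$ lies
in the parabolic subgroup $M$, then $L_i$ acts nontrivially on $[O_p(M),L_i]$,
and this group lies in $O_p(\gen{A^M})\leq Q_i$.

\begin{lemma}\label{L:Borel}
For each $i\in I$, some parabolic subgroup $M_i$ contains both $X_i$ and $N$. In
particular, $N$ permutes the $X_i$ and $B\norm N$. Moreover, $B/A$ is a
$p'$-group, and $B$ normalizes each $X_i$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{L:good}(b) and \ref{L:push}(a), $P=\gen{X_i,S}$ is minimal
parabolic and has no $SL_2$-block. Let $Q$ be given by Lemma~\ref{L:pushup}(b)
with $T_1=A$. Then $C_S(Q)=C_{O_p(P)}(Q)\norm P$. The group $C_N(Q)$ centralizes
$Q$ and $A/Q$, and $C_N(A)\leq A$. So $C_N(Q)$ is a normal $p$-subgroup of $N$,
and it equals $C_S(Q)$. We may therefore take $M_i=N_\L(QC_S(Q))$.

Let $C_i$ be the normalizer of $A$ in $\gen{A^{M_i}}$. Then
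$N_{X_i}(A)\leq C_i\norm N$, and $C_i/A$ is an abelian $p'$-group. Hence $B/A$ is
a $p'$-group. Let $h\in C_i$ and $j\in I$, and take $t_j\in C_j/A$ as in (L3). As
$[t_j,h]\in C_i/A$, we have
\[
1=[t_j,h,h]=t_j\,(t_{jh})^{-2}\,t_{jh^2}
\]
in $C_j/A$. Suppose that $jh\neq j$. By (L3) and (L4), the right side acts on
$A/Q_j\Phi(A)$ as $\lambda^e$, where $e=a(j,j)-2a(jh,j)+a(jh^2,j)$ satisfies
$1\leq e\leq6$. This is impossible, since $\lambda$ has order $p-1\geq10$.
\end{proof}

Put $P_i=X_iB\leq M_i$. For $J\subseteq I$, let $Q_J$ be the largest subgroup of
$A$ which is normal in $P_j$ for all $j\in J$, and put $U_J=\gen{U_j\mid j\in J}$.
We write $Q_{ij}$ for $Q_{\{i,j\}}$.

\begin{lemma}\label{L:pairs}
Let $i\neq j$ in $I$. There is a finite group $\ov P_{ij}$, together with
homomorphisms from $P_i$ and $P_j$ to $\ov P_{ij}$ which agree on $B$ and whose
kernels lie in $B$ and meet $A$ in $Q_{ij}$, with the following properties. The
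group $E=O^{p'}(\ov P_{ij})$ is a Lie product with Sylow subgroup $\ov A$ and
exactly two rank one subgroups $\ov X_i$ and $\ov X_j$, and $\ov P_{ij}=E\ov B$.
Moreover, one of the following holds:
\begin{itemize}
\item[(1)] $P_i$ and $P_j$ generate a subgroup $P_{ij}$ of $\L$, and
$\ov P_{ij}=P_{ij}/Q_{ij}$; or
\item[(2)] $E$ is simple, and $L_i$ and $L_j$ centralize $Q_{ij}$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $Q=Q_{ij}$, and assume first that $C_A(Q)\leq Q$. As $A\leq N_S(Q)$ is
strongly closed, we may conjugate by an element of $N$ so that $Q$ is fully
normalized. Then $D=QC_S(Q)$ is centric. The group $C_{P_i}(Q)$ has the central
Sylow subgroup $Z(Q)$, so it equals $Z(Q)\times O$ with $O$ a normal
$p'$-subgroup of $P_i$. This subgroup centralizes the quasisimple group
$X_i/Q_i$, so $[O,A]\leq O\cap Q_i=1$. As $A$ is centric, $O=1$.

Now $C_S(Q)$ centralizes $A/Q$, so it normalizes $Q_i$. Working in $M_i$, we see
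that it normalizes $X_i$ and $P_i$. Hence $[C_S(Q),P_i]\leq C_{P_i}(Q)\leq Q$, and
$P_i\leq N_\L(D)$. Likewise $P_j\leq N_\L(D)$. By Proposition~\ref{P:closed}(c),
$X_i$ and $X_j$ are rank one subgroups of $N_\L(D)$ over $A$. So (1) holds by
(L1).

Assume next that $C_A(Q)\nleq Q$. If $C_A(Q)$ lay in $Q_i\cap Q_j$, it would be
normal in $P_i$ and $P_j$. So we may assume that $C_A(Q)\nleq Q_i$, and then
$[Q,L_i]=1$. Put $R=[Q_i,L_i]$. Then $R\leq C_A(Q)$ and $R\nleq Q$, so $L_i$ acts
nontrivially on $Q_i/Q$. We claim that $L_j$ acts nontrivially on $Q_j/Q$. If
$R\leq Q_j$, this holds because $RQ$ is not normal in $P_j$. If $R\nleq Q_j$, it
holds because then $[Q,L_j]=1$.

Let $\widehat Q$ be the largest subgroup of $B$ normal in $P_i$ and $P_j$, so
that $\widehat Q\cap A=Q$. For $k\in\{i,j\}$, the normal subgroup
$C=C_{P_k}(Q_k/Q)$ does not contain $L_k$. So it centralizes $X_k/Q_k$ and lies
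in $B$. Thus $O^p(C)=O^p(C_B(A/Q))$. This group does not depend on $k$, so it
lies in $\widehat Q$. Hence $P_i/\widehat Q$ and $P_j/\widehat Q$ have
characteristic $p$, and Theorem~\ref{T:DS} provides $\ov P_{ij}$. As $\ov A$ is
normal in $\ov B$, it lies in the socle by (L4). Finally, $U_i\nleq Q_j$ by (L3),
and $U_i$ centralizes $Q$. So $[Q,L_j]=1$, and (2) holds.
\end{proof}

In both cases $\ov B$ is the Borel subgroup of a $BN$-pair of $\ov P_{ij}$. Let
$2m_{ij}$ be the order of its Weyl group, and let $W=\gen{s_i\mid i\in I}$ be the
Coxeter group with matrix $(m_{ij})$ and length function $\ell$. Write $W_J$ for
$\gen{s_j\mid j\in J}$. No group is yet known to contain all the $P_i$, so we let
$W$ act on $A$ by partial maps instead.

Fix a complement $H$ to $A$ in $B$. The group $Q_iH$ is the stabilizer of two
points in the doubly transitive action of $P_i$ on the cosets of $B$. An element
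of $L_i$ interchanging these points normalizes $Q_iH\cap L_iH=(Q_i\cap L_i)H$. By
the Schur--Zassenhaus theorem, we may choose such an element
$n_i\in N_{L_i}(H)$. By (L5), $C_A(H)\leq Q_i$. So $H^*=N_B(H)=C_A(H)H$ equals
$N_{Q_iH}(H)$. It is normalized by $n_i$ and contains $n_i^2$.

Let $c_i\colon Q_i\to Q_i$ be conjugation by $n_i$, viewed as a partial map on
$A$. Its domain consists of those $a\in A$ with $a^{n_i}\in B$. For a word
$f=i_1\cdots i_k$ in $I$, let $A_f$ and $A^f$ be the domain and the image of
$c_f=c_{i_1}\cdots c_{i_k}$. These are $H^*$-invariant subgroups of $A$.

Consider the two alternating words in $i$ and $j$ of length $m_{ij}$. Both give
maps with domain $Q_{ij}$, since only the identity of $\ov A$ fixes a chamber
opposite to $\ov B$. In case (1) of Lemma~\ref{L:pairs}, the two maps differ by
conjugation with an element of $C_A(H)$, by (L5). In case (2), both are the
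identity. Any two reduced words for $w\in W$ are related by braid moves. So the
groups $A_w=A_f$ and $A^w=A^f$ do not depend on the reduced word $f$ for $w$. As
$n_i^2\in H^*$, we also have $A_w=A^{w^{-1}}$.

\begin{lemma}\label{L:cover}
If $\ell(ws_i)>\ell(w)$, then $A^wQ_i=A$. Consequently, if $i_1\cdots i_k$ is a
reduced word for $w$, then $|A:A_w|$ equals $q_w:=\prod_l|A:Q_{i_l}|$. In
particular, $W$ is finite.
\end{lemma}

\begin{proof}
We use induction on $\ell(w)$, and we may assume that $w\neq1$. Choose $j$ with
$\ell(ws_j)<\ell(w)$. Write $w=uv$, where $1\neq v\in W_{\{i,j\}}$ and $u$ is
shortest in $wW_{\{i,j\}}$. By induction, $A^u$ covers both $A/Q_i$ and $A/Q_j$.
It is $H$-invariant, and by (L3) an element of $H$ acts by different scalars on
the two direct factors of $\ov A/\Phi(\ov A)$ in $\ov P_{ij}$. So $A^uQ_{ij}=A$.
As $Q_{ij}$ is invariant under $c_i$ and $c_j$, it follows that $A^wQ_{ij}=A^v$.
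Since $\ell(vs_i)>\ell(v)$, the image of $A^v$ in $\ov P_{ij}$ contains the $i$th
fundamental root group. Thus $A^wQ_i=A$. The other statements follow from
$|A_w:A_{ws_i}|=|A^w:A^w\cap Q_i|$.
\end{proof}

\begin{lemma}\label{L:core}
Let $J$ be a connected component of the diagram of $W$, and let $w_0$ be the
longest element of $W_J$.
\begin{itemize}
\item[(a)] $Q_J=A_{w_0}\geq C_A(H)$.
\item[(b)] If $j\in J$ and $k\notin J$, then $U_k\norm P_j$. In particular,
$U_k\leq Q_J$.
\item[(c)] $A=U_JQ_J$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{(a)}: Put $Q=A_{w_0}$. Then $Q$ contains $Q_J$ and $C_A(H)$, so we must
show that $Q\norm P_i$ for $i\in J$. Put $R_i=A_{s_iw_0}$. From
$w_0=s_i(s_iw_0)$ we get $Q\leq Q_i$ and $Q^{n_i}=R_i\cap Q_i$. Also $Q\leq R_i$,
because a reduced word for $s_iw_0$ extends on the right to one for $w_0$. Hence
$Q=R_i\cap Q_i$ is normalized by $n_i$ and by $R_i$.

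We show by downward induction on $\ell(w)$ that $A_w$ normalizes $Q$ for each
$w\in W_J$. Let $w\neq w_0$, and choose $i\in J$ with $\ell(ws_i)>\ell(w)$. A
reduced word for $w^{-1}$ extends on the right to one for $s_iw_0$. So
$R_i\leq A_{w^{-1}}=A^w$. By Lemma~\ref{L:cover}, $R_i=A^{w_0s_i}$ covers $A/Q_i$,
and thus $A^w=R_i(A^w\cap Q_i)$. Apply $c_f^{-1}$ for a reduced word $f$ for $w$.
This map preserves $Q$, so $A_w$ is generated by $A_{ws_i}$ and a subgroup
normalizing $Q$. The induction is complete. Taking $w=1$, we see that $Q$ is
normal in $\gen{A,H,n_i}=P_i$.

\textbf{(b)}: Here $m_{jk}=2$, so case (1) of Lemma~\ref{L:pairs} holds. The group
$L_kQ_{jk}/Q_{jk}$ is a normal component of $\ov P_{jk}$, so
$L_k=O^p(L_kQ_{jk})\norm P_{jk}$. As $P_j$ normalizes $U_kQ_{jk}$, it normalizes
$U_kQ_{jk}\cap L_k=U_k$.

\textbf{(c)}: The group $B$ is generated by $A$ and the groups $N_{L_i}(A)$, and
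the latter centralize $A/U_I$. So $H$ centralizes $A/U_I$, and $A=U_IC_A(H)$. Now
use (a) and (b).
\end{proof}

\section{The $BN$-pair and the proof of Theorem~\ref{T:main}}\label{S:proof}

We keep the hypothesis and notation of Section~\ref{S:coxeter}.

\begin{proposition}\label{P:identify}
Let $J$ be a connected component of the diagram with $|J|\geq2$. Then there are a
simple group $K$ of Lie type in characteristic $p$ and of rank $|J|$, and
homomorphisms $X_j\to K$ for $j\in J$, with the following properties. They agree
on $A$ and induce an isomorphism from $A/Q_J$ to a Sylow subgroup $U$ of $K$.
Their images are the rank one subgroups of $K$ over $U$.
\end{proposition}

\begin{proof}
For $|J|=2$ this follows from Lemma~\ref{L:pairs}, so let $|J|\geq3$.

\step{1} We show that Lemma~\ref{L:pairs}(1) holds for all $i\neq j$ in $J$.

Suppose that (2) holds. Some $k\in J-\{i,j\}$ is adjacent to $i$ or $j$, say to
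$j$. Lemma~\ref{L:cover}, applied to the longest element of $W_{\{i,j\}}$, gives
$Q_{ij}Q_k=A$. So $N_{L_j}(A)$ centralizes $A/Q_k$. This contradicts (L3) in
$\ov P_{jk}$.

For the rest of the proof, factor out $Q_J$ from $B$, the $P_j$ and the $P_{ij}$,
keeping the same notation. By Lemma~\ref{L:core}(a), we now have $H^*=H$, and the
$n_j$ satisfy the braid relations in the groups $P_{ij}$.

\step{2} We construct a finite group containing the $P_j$.

For a reduced word $f=i_1\cdots i_k$ in $J$, consider the $(B,B)$-biset
\[
\Omega(f)=Bn_{i_1}B\times_B\cdots\times_BBn_{i_k}B
\]
with base point $[n_{i_1},\dots,n_{i_k}]$. For the empty word, take $B$ with base
point $1$. If $f$ represents $w$, then $\Omega(f)/B$ has $q_w$ elements, and the
stabilizer in $A$ of its base point is $A_w$. So $\Omega(f)$ is a transitive
biset by Lemma~\ref{L:cover}. If $f'$ arises from $f$ by a braid move, then
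multiplication in $P_{ij}$ gives an isomorphism $\Omega(f)\cong\Omega(f')$ of
pointed bisets. By transitivity, such an isomorphism is unique. Thus each
$w\in W_J$ determines a pointed biset $\Omega(w)$ up to unique isomorphism. Let
$\Omega$ be the disjoint union of these bisets.

Let $J'\subseteq J$ with $1\leq|J'|\leq2$, and let $w$ be shortest in $W_{J'}w$.
The Bruhat decomposition of $P_{J'}$ gives a canonical identification
\[
\bigsqcup_{v\in W_{J'}}\Omega(vw)=P_{J'}\times_B\Omega(w).
\]
This defines a faithful left action of $P_{J'}$ on $\Omega$ which extends the
left action of $B$ and commutes with the right action. By the uniqueness of the
identifications, the action of $P_{ij}$ restricts to those of $P_i$ and $P_j$.
Let $G$ be the permutation group on $\Omega$ generated by the $P_j$.

\step{3} We identify $G$.

By the braid relations, the product $n_w\in G$ of the $n_j$ along a reduced word
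for $w$ is well defined. If $\ell(s_jw)>\ell(w)$, then $B=HQ_jA_w$ by
Lemma~\ref{L:cover}. Hence $n_jBn_w\subseteq Bn_{s_jw}B$, and
$P_jn_wB=Bn_wB\cup Bn_{s_jw}B$. So $G$ is the union of the double cosets
$Bn_wB$. These are distinct, as $n_w$ sends the base point of $\Omega(1)$ to that
of $\Omega(w)$. Therefore $B$ and $\gen{H,n_j\mid j\in J}$ form a $BN$-pair in
the finite group $G$, with irreducible Weyl group $W_J$ of rank at least $3$.

By Tits' classification \cite[Theorem~11.7]{TitsBN}, the group induced by $G$ on
its building lies between a simple group $K$ of Lie type and $\Aut(K)$, and the
building is that of $K$. The characteristic is $p$, since each $|P_j:B|-1$ is a
power of $p$. As we have factored out $Q_J$, the group $A$ acts faithfully on the
building. It is the normal Sylow $p$-subgroup of $B$, and it has order
$q_{w_0}=|K|_p$ by Lemmas~\ref{L:cover} and \ref{L:core}(a). So its image is a
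Sylow subgroup $U$ of $K$, and the groups $X_j=\gen{A^{P_j}}$ map onto the rank
one subgroups over $U$.
\end{proof}

Let $\J$ be the set of connected components $J$ such that $[Q_J,L_j]=1$ for all
$j\in J$. As $[Q_j,L_j]\neq1$, each $J\in\J$ has at least two nodes.

\begin{lemma}\label{L:split}
Let $J\in\J$, and let $K$ be as in Proposition~\ref{P:identify}. Then
$A=U_J\times Q_J$, and the systems $\F_{U_J}(L_jU_J)$ with $j\in J$ generate a
subsystem $\E_J$ isomorphic to $\F_U(K)$.
\end{lemma}

\begin{proof}
Put $Z=U_J\cap Q_J$ and $Y_j=L_jU_J$. Then $Z\leq Z(Y_j)$. By
Lemma~\ref{L:core}(c), $U_J/Z\cong U$, and $Y_j/Z$ maps onto the $j$th rank one
subgroup of $K$ with kernel a $p'$-group. By (L1), it suffices to prove that
$Z=1$.

The class of the central extension $U_J$ in $H^2(U;Z)$ is stable under the
fusion system of each rank one subgroup, and hence under $\F_U(K)$. As
$H^2(K;Z)=0$ by (L1), this class is zero by the stable elements theorem. By
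Gasch\"utz's theorem there is a retraction $Y_j\to Z$. The number of retractions
is a power of $p$, so one of them, say $\rho_j$, is $H$-equivariant.

The restrictions of two of the $\rho_j$ to $U_J$ differ by an $H$-equivariant
homomorphism $U_J/Z\to Z$. The groups $H\cap X_j\leq L_j$ with $j\in J$
centralize $Z$, and by (L3) their commutators with $U_J/Z$ generate $U_J/Z$. So
this homomorphism is trivial. Thus the $\rho_j$ have a common restriction $\rho$
to $U_J$. As $\rho_j$ is trivial on $L_j=O^p(L_j)$, the map $\rho$ is trivial on
each $U_j$. Hence $Z=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Proposition~\ref{P:A} and the Frattini argument, each parabolic subgroup $M$
equals $\gen{A^M}N_M(A)$. So Proposition~\ref{P:closed} and (L1) give the
following.
\begin{itemize}
\item[($**$)] Each morphism of $\F$ between subgroups of $A$ is a composite of
morphisms in the systems $\F_A(X_i)$ and of conjugations by elements of $N$.
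\end{itemize}
Also $Q_I$ is normal in each parabolic subgroup, so $Q_I\leq O_p(\F)$.

\step{1} We show that $\E_J$ is a component of $\F$ for each $J\in\J$.

By Lemmas~\ref{L:core}(b) and \ref{L:split}, the groups $U_J$ with $J\in\J$
generate their direct product $T$. If $J\in\J$ and $k\notin J$, then $L_k$
normalizes $U_J$ and $U_k\leq Q_J$ centralizes it, so $L_k$ centralizes $U_J$.
Hence the systems $\F_T(L_jT)$, for $j$ in the members of $\J$, generate the
direct product $\E$ of the $\E_J$. This system is saturated. Each $\E_J$ is
simple \cite{OR}, so $O^{p'}(\E)=\E$.

By Lemma~\ref{L:Borel}, $N$ normalizes $T$ and $\E$. As $X_i=L_iA$, statement
($**$) shows that $T$ is strongly closed, and that each morphism of $\F$ between
subgroups of $T$ is a morphism of $\E$ followed by conjugation with an element
of $N$. So $\E$ is weakly normal in $\F$. By Craven's theorem \cite{Craven},
$\E=O^{p'}(\E)$ is normal in $\F$. Its simple direct factors are therefore
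components of $\F$.

\step{2} We show that $\F$ has no other components.

Suppose otherwise, and let $T_0$ be the Sylow subgroup of the product of the
other components. Recall from \cite[Chapter~9]{AschbacherFit} that $\F$ permutes
its components, that these have nonabelian Sylow subgroups, and that $F^*(\F)$ is
their central product with $O_p(\F)$. So $T_0$ is nonabelian and strongly closed,
and it centralizes $T$ and $Q_I$. Some abelian normal subgroup of $S$ lies in
$T_0$ and properly contains $Z(T_0)$. It lies in $A$ by Proposition~\ref{P:A}, so
$A\cap T_0\nleq Q_I$. In particular, $I\neq\varnothing$.

Call a subgroup of $A$ \emph{closed} if it is strongly closed in each
$\F_A(P_i)$. Then $A\cap T_0$ is closed, and so is $Q_J$ for each connected
component $J$, by Lemma~\ref{L:core}(b). Choose a closed subgroup
$C\leq A\cap T_0$ minimal subject to $C\nleq Q_I$. A closed subgroup of $Q_i$ is
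normal in $P_i$, so $C\nleq Q_i$ for some $i$. Thus $L_i\leq\gen{C^{X_i}}$.

Let $J$ be the connected component containing $i$. By minimality,
$C\cap Q_J\leq Q_I$. So $C$ centralizes both $C\cap Q_J$ and $Q_J/(C\cap Q_J)$,
and therefore $L_i$ centralizes $Q_J$. If $j$ is adjacent to $i$, then
$U_i\nleq Q_j$ by (L3), and so $L_j$ centralizes $Q_J$ as well. As $J$ is
connected, $J\in\J$. But now $[Q_i,L_i]\leq U_i\leq T$ is centralized by $C$, and
hence by $L_i$. This gives $[Q_i,L_i]=1$, which is the final contradiction.
\end{proof}

\begin{remark}\label{R:seven}
Theorem~\ref{T:main} and Corollary~\ref{C:main} fail for $p=7$. Let $S$ be a
Sylow $7$-subgroup of $G_2(7)$, and let $Q\cong7^{1+4}_+$ and $R$ be the
unipotent radicals of the two maximal parabolic subgroups containing $S$. Among
the exotic systems of Parker and Semeraro \cite{PS} is the one obtained from the
fusion system of the Monster by removing its pearls. Its essential subgroups are
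$Q$ and $R$, with outer automizers $C_3\times2{\cdot}S_7$ and $GL_2(7)$, and its
centric radical subgroups are $S$, $Q$ and $R$. Since $SL_2(7)$ has two
noncentral chief factors on $R$, this system has no generalized pearl. The
action of $2{\cdot}A_7$ on $Q/Z(Q)$ shows that Proposition~\ref{P:quartic} also
fails for $p=7$.
\end{remark}

\end{document}
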